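\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\G}{\mathscr{G}}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\wt}{\widetilde}

\title{Scaling limits of a KPZ-type equation driven by log-correlated noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the KPZ-type equation with log-correlated noise that Dembo and Yang derived from a Laplacian growth model, and its analogue in every dimension. At time $T$, its fluctuations have size $T^{1/2}$ over distances $T^{3/4}$. After renormalization, the viscosity and the noise cutoff can be removed along subsequences, with convergence in every $L^p$ on the original probability space. The limits are non-Gaussian Hopf--Lax kernels, and they are measurable functions of the noise. We deduce that the equation on the line has no KPZ fixed point scaling limit, which answers a question of Dembo and Yang. Uniqueness of the limit is not proved.
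\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An interface that grows wherever a diffusing particle touches it is driven by the fluctuations of the particle's boundary local time, and these are correlated over long distances. Dembo and Yang \cite{DY} made this precise for a Laplacian growth model related to once-reinforced and origin-excited random walks. In the plane, after two successive limits and for short times, their height function is described by
\begin{equation}\label{eq:DY}
\partial_t h=\Delta h+|\nabla h|^2+(-\mathscr L)^{-1/2}\xi .
\end{equation}
Here $\xi$ is space-time white noise and $\mathscr L$ is the Dirichlet-to-Neumann operator. For a half-plane, $-\mathscr L=(-\Delta)^{1/2}$, so the forcing is white in time and log-correlated in space.

The main question about such an equation is what it looks like at large scales. Two forms of it are left open in \cite[Section 1.4]{DY}. Does \eqref{eq:DY}, posed on the line, converge to the KPZ fixed point? Can the singular limit be taken once the Laplacian is dropped? The two are linked, because zooming out sends the viscosity to zero. In this regime the nonlinearity is not a perturbation at any scale, and no exact formula or explicit invariant measure is known.

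The purpose of this paper is to construct large-scale limits of \eqref{eq:DY}. We prove the following.
\begin{enumerate}
\item After rescaling, the fluctuations are of order one and are stable under small perturbations of the noise, uniformly in the viscosity and the cutoff (Theorem \ref{thm:bounds}).
\item Both regularizations can be removed along subsequences, in every $L^p$. The limits are functions of the noise (Theorem \ref{thm:limit}).
\item No rescaling of \eqref{eq:DY} converges to the KPZ fixed point (Theorem \ref{thm:nokpz}).
\end{enumerate}

\subsection{The equation and its regularizations}
We work in any dimension, with the forcing $(-\Delta)^{-d/4}\xi$.

\begin{construction}\label{con}
Fix $d\geq1$, a white noise $\xi$ on $\R\times\R^d$, a cutoff $\e\in(0,1]$ and a viscosity $\nu>0$.
\begin{enumerate}
\item For $x\in\R^d$, let $\phi_x\in L^2(\R^d)$ be the real function with unitary Fourier transform
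\[
\widehat{\phi_x}(k)=(2\pi)^{-d/2}|k|^{-d/2}\,\mathbf 1_{|k|\leq1/\e}\,\big(e^{-ik\cdot x}-\mathbf 1_{|k|\leq1}\big),
\]
and set $W(dt,x)=\int\phi_x(z)\,\xi(dt,dz)$. This is $(-\Delta)^{-d/4}\xi$ with the frequencies above $1/\e$ removed. The last indicator subtracts a function of time alone, which removes the divergence at $k=0$.
\item For a continuous path $\gamma$ on $[s,t]$, let $H(\gamma)=\int_s^tW(du,\gamma_u)$. Let $\mathrm E$ average over a Brownian bridge of diffusivity $\nu$ from $(s,x)$ to $(t,y)$, and define
\begin{equation}\label{eq:F}
F_{\e,\nu}(s,x;t,y)=\nu\log \mathrm E\big[e^{H(\gamma)/\nu}\big]-\frac{|y-x|^2}{2(t-s)} .
\end{equation}
\end{enumerate}
\end{construction}

By the Feynman--Kac formula, the Cole--Hopf solution of
\begin{equation}\label{eq:kpz}
\partial_th=\tfrac\nu2\Delta h+\tfrac12|\nabla h|^2+\dot W
\end{equation}
with initial data $h_0$ is
\begin{equation}\label{eq:ch}
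h(t,y)=\nu\log\int(2\pi\nu t)^{-d/2}\exp\big\{\nu^{-1}[h_0(x)+F_{\e,\nu}(0,x;t,y)]\big\}\,dx .
\end{equation}
The narrow wedge solution is $F_{\e,\nu}(0,0;t,y)$, up to a function of $t$.

At fixed $\nu$, the cutoff can be removed in the classical way; see \cite{HHNT} for the general theory. After subtracting an explicit multiple of $t-s$ from $F_{\e,\nu}$, the variable $e^{F_{\e,\nu}/\nu}$ is a martingale in $1/\e$. It is bounded in $L^2$, because a logarithmic singularity integrated along a Brownian path has all exponential moments. Its limit is positive by the zero-one law, and this defines $F_{0,\nu}$. Our estimates are uniform in $\e$, so they extend to $\e=0$. For $d=1$, $\nu=1$ and $\e=0$, equation \eqref{eq:kpz} is \eqref{eq:DY} on the line, after a change of units.

For $\lambda\geq\e$, a dilation of $\xi$ gives
\begin{equation}\label{eq:scaling}
\lambda^{-2/3}F_{\e,\nu}(\lambda^{4/3}s,\lambda x;\lambda^{4/3}t,\lambda y)=F_{\e/\lambda,\;\nu\lambda^{-2/3}}(s,x;t,y)+B_t-B_s .
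\end{equation}
The right side is computed from the dilated noise. The term $B$ is a multiple of a Brownian motion, linear in $\xi$ and independent of the choice of $x,y,\e,\nu$. So the large-scale limit of a fixed equation is the limit $\e,\nu\to0$.

\subsection{The inviscid singular limit}
For $\delta\in(0,1]$, a \emph{$\delta$-perturbation} of $\xi$ is $\xi'=(1-\delta)\xi+\sqrt{2\delta-\delta^2}\,\xi^*$, where $\xi^*$ is an independent copy.

\begin{theorem}\label{thm:bounds}
Let $\e\in[0,1]$, $\nu\in(0,1]$ and $p\geq2$. Let $F=F_{\e,\nu}(0,0;1,0)$, and let $F'$ be the same quantity computed from a $\delta$-perturbation of $\xi$. Then
\begin{equation}\label{eq:main}
\|F-\E F\|_p\leq C,\qquad \|F-F'\|_p\leq C\delta^{1/6},
\end{equation}
and for all $y\in\R^d$,
\begin{equation}\label{eq:incr}
c\log(1+|y|^2)\leq\Var\big(F_{\e,\nu}(0,0;1,y)-F\big)\leq C\log(2+|y|).
\end{equation}
The constants $c,C>0$ depend only on $d$ and $p$.
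\end{theorem}

\begin{theorem}\label{thm:limit}
Let $\e_n\geq0$ and $\nu_n>0$ tend to zero. There are a subsequence, constants $c_n$ and a random field $\LL$ such that, for all rational $s<t$, all compact $K\subset\R^{2d}$ and all $p<\infty$,
\[
\Big\|\sup_{(x,y)\in K}\big|F_{\e_n,\nu_n}(s,x;t,y)-c_n(t-s)-\LL(s,x;t,y)\big|\Big\|_p\to0 .
\]
The limit has the following properties.
\begin{enumerate}
\item $\LL(s,\cdot\,;t,\cdot)$ is continuous, and it is a measurable function of $\xi$ restricted to $[s,t]\times\R^d$.
\item For rational $s<t<u$, we have $\LL(s,x;u,z)=\max_y\,[\LL(s,x;t,y)+\LL(t,y;u,z)]$.
\item $\LL$ satisfies \eqref{eq:main} and \eqref{eq:incr}, and it is not a Gaussian field.
\item Let $h_n$ be the solutions \eqref{eq:ch} with bounded continuous data $h_0$. For rational $t>0$ and each $y$, we have $h_n(t,y)-c_nt\to\max_x[h_0(x)+\LL(0,x;t,y)]$ in probability.
\end{enumerate}
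\end{theorem}

Some comments on these statements are in order.
\begin{itemize}
\item By \eqref{eq:scaling} and \eqref{eq:incr}, the narrow wedge solution with $\nu=1$ satisfies $\Var(h(T,T^{3/4}y)-h(T,0))\asymp T$ for each $y\neq0$. These are the exponents predicted by Medina, Hwa, Kardar and Zhang \cite{MHKZ}.
\item No relation between $\e_n$ and $\nu_n$ is needed. Sending $\nu_n$ to zero much faster than $\e_n$ gives the vanishing-viscosity form of the singular limit without a Laplacian.
\item The convergence holds for a fixed noise, so no new randomness appears in the limit. This differs from the KPZ class, whose limit is a black noise and decouples from the driving white noise \cite{HP}.
\end{itemize}

\subsection{The KPZ fixed point is not a scaling limit}
Started from a narrow wedge, the KPZ fixed point at time one is $\mathcal A(x)-x^2$, where $\mathcal A$ is the stationary Airy$_2$ process \cite{MQR}.

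\begin{theorem}\label{thm:nokpz}
Let $h$ be the narrow wedge solution of \eqref{eq:kpz} with $d=1$, $\nu=1$ and $\e=0$. There are no $T_n\to\infty$ and $\alpha_n,\beta_n>0$ for which $\alpha_n^{-1}[h(T_n,\beta_nx)-h(T_n,0)]$ converges to $\mathcal A(x)-\mathcal A(0)-x^2$ in finite-dimensional distributions.
\end{theorem}

\subsection{Background and previous work}

\subsubsection{Correlated environments}
For spatial covariances that decay like $|x|^{-\theta}$, Lacoin \cite{Lac} bounded the wandering exponent of the polymer below by $3/(4+\theta)$. The upper bound $3/4$ goes back to M\'ejane \cite{Mej}. The closest work to ours is by Dembin, Elboim and Peled \cite{DEP}. They found the exact exponents for ground states in fractional Brownian disorder with Hurst index in $(0,1)$; see also \cite{OPW} for index $1/2$. There the variance contributed by small scales is summable. Log-correlated noise is the excluded endpoint, where the Poincar\'e inequality charges every scale equally. Section \ref{sec:shear} uses the shear argument of \cite{Mej,DEP}.

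\subsubsection{Superconcentration and chaos}
We bound fluctuations through the overlap of two polymers in correlated environments, following Chatterjee \cite{Cha}. The usual way to control such an overlap is hypercontractivity, as in \cite{BKS}. Basu, Sidoravicius and Sly \cite{BSS} recently went beyond it for rotationally invariant first passage percolation, by proving chaos at many scales. Our argument is also multi-scale, but its gain comes from Gaussian isoperimetry \cite{Bor}, in the elementary form of Kindler and O'Donnell \cite{KO}.

\subsection{A word about uniqueness}
We do not prove that $\LL$ is independent of the subsequence, or that it is exactly self-similar. For the Liouville quantum gravity metric, tightness \cite{DDDF} and uniqueness \cite{GM} were likewise separate steps. We also work only on $\R^d$ and with Cole--Hopf solutions, and we do not revisit the passage from the growth model to \eqref{eq:DY}.

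\subsection{Organization of the paper}
Section \ref{sec:notation} fixes notation. Section \ref{sec:outline} reduces \eqref{eq:main} to two estimates on the polymer and explains the method. Sections \ref{sec:shear}--\ref{sec:sep} prove these estimates. Section \ref{sec:limit} proves \eqref{eq:incr} and Theorem \ref{thm:limit}, and Section \ref{sec:nokpz} proves Theorem \ref{thm:nokpz}. The appendix contains three auxiliary estimates.

\section{Notation}\label{sec:notation}

Unless stated otherwise, $\e,\nu\in(0,1]$ and $F=F_{\e,\nu}(0,0;1,0)$.
\begin{enumerate}
\item We write $a\lesssim b$ if $a\leq Cb$, with $C$ depending only on $d$ and $p$. We set $L(t)=\log(e/t)$ for $t\in(0,1]$. The unlabelled norm $\|\cdot\|$ and the product $(\cdot,\cdot)$ are those of the relevant deterministic $L^2$ space.
\item The polymer measure $\pi$ is the bridge law reweighted by $e^{H/\nu}$, and $\langle\cdot\rangle$ is its expectation. A sample from $\pi$ is called $\gamma$. The symbols $\P$, $\E$ and $\|\cdot\|_p$ average over both noises and samples. Different samples are conditionally independent given the noises.
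\item $\phi^{\lo}_x$ is the part of $\phi_x$ with $|k|\leq1$. It satisfies $\|\phi^\lo_x\|^2\lesssim\min\{|x|^2,\log(2+|x|)\}$.
\item The Malliavin derivative of $F$ is $DF=\langle\Phi_\gamma\rangle$, where $\Phi_\gamma(t,\cdot)=\phi_{\gamma_t}$ for $t\in[0,1]$.
\item For an interval $I\subset[0,1]$, the $\sigma$-field $\G_I$ is generated by the noise at times outside $I$. A \emph{$\delta$-perturbation on $I$} changes the noise only at times in $I$. We set
\[
v_p(I)=\|F-\E[F\mid\G_I]\|_p .
\]
\item $A=A(\e,\nu)$ is the smallest number $\geq e$ such that $v_2(I)^2\leq A|I|L(|I|)$ for all intervals $I\subset[0,1]$.
\end{enumerate}
For fixed $\e$ and $\nu$, we have $\Var H(\gamma)\leq C_\e+C\log(2+\sup|\gamma|)$ for each fixed path. So the partition function has all positive moments, and all negative moments by Jensen's inequality. This justifies the Gaussian calculus below. It also gives $\sup_s\E\|\phi_{\gamma_s}\|^2<\infty$, so $A<\infty$ by the Poincar\'e inequality. \emph{Implied constants never depend on $A$.}

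\section{Outline of the proof of Theorem \ref{thm:bounds}}\label{sec:outline}

We estimate the polymer in terms of the unknown constant $A$, and then show that $A\lesssim\log^4A$.

\subsection{Step 1: regularity of the polymer}
Define
\[
w(\tau)^2=\tau\big(\sqrt{A\tau L(\tau)}+\nu\big).
\]

\begin{prop}\label{prop:path}
For $s,t\in[0,1]$, we have $\|\gamma_s-\gamma_t\|_2\lesssim w(|s-t|)$. In particular, $\|\gamma_s\|_2\lesssim A^{1/4}$ and $\|\log(2+|\gamma_s|)\|_p\lesssim\log A$.
\end{prop}

\subsection{Step 2: separation under a small perturbation}
The following is the main estimate of the paper.

\begin{prop}\label{prop:sep}
Let $s$ be an interior point of $I\subset[0,1]$, and let $t_0=\operatorname{dist}(s,\partial I)$. Let $\gamma$ and $\gamma'$ be sampled in $\xi$ and in a $\delta$-perturbation of $\xi$ on $I$. There are $c,C>0$, depending only on $d$, such that if $m\geq C\log^4(AL(t_0))$ and $\ell:=t_0^{3/4}e^{-m}\geq\e$, then
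\[
\P(|\gamma_s-\gamma'_s|\leq\ell)\lesssim \exp(-m^{1/4})+\exp(-c\sqrt\delta\,m^{3/4}).
\]
\end{prop}

\subsection{Proof of \eqref{eq:main}, assuming Propositions \ref{prop:path} and \ref{prop:sep}}\label{sec:boot}
Lemma \ref{lem:kernel} gives $(\phi_x,\phi_y)\lesssim K(x,y)$, where
\[
K(x,y)=\log(2+|x|)+\log(2+|y|)+\log\Big(1+\frac1{\e\vee|x-y|}\Big).
\]
Integrating the tail bound of Proposition \ref{prop:sep} and using Proposition \ref{prop:path}, we get
\begin{equation}\label{eq:K}
\|K(\gamma_s,\gamma'_s)\|_p\lesssim L(t_0)+\log^4A+\delta^{-2/3}.
\end{equation}

Let $T_u$ be the Ornstein--Uhlenbeck semigroup acting on the noise in $I$. Thus $T_u$ averages over a $(1-e^{-u})$-perturbation on $I$, and $T_\infty F=\E[F\mid\G_I]$. Two conditionally independent such perturbations are $(1-e^{-2u})$-perturbations of each other. If $\gamma,\gamma'$ are sampled in them, then
\begin{equation}\label{eq:overlap}
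\|\mathbf 1_IDT_uF\|^2=e^{-2u}\int_I\E[(\phi_{\gamma_s},\phi_{\gamma'_s})\mid\xi]\,ds .
\end{equation}
Let $N_u$ be the $L^p$ norm of $\|\mathbf 1_IDT_uF\|$. The average of $L(t_0)$ over $s\in I$ is $\lesssim L(|I|)$. So \eqref{eq:K} and Minkowski's inequality give
\begin{equation}\label{eq:N}
N_u^2\lesssim|I|\big(L(|I|)+\log^4A+u^{-2/3}\big),\qquad 0<u\leq1 .
\end{equation}

Lemma \ref{lem:pisier}, applied to $T_uF$, shows that $\|T_uF-T_{2u}F\|_p\lesssim\sqrt u\,N_u$ and $\|T_1F-T_\infty F\|_p\lesssim N_1$. Summing over dyadic $u$ gives
\[
v_p(I)^2\lesssim|I|\big(L(|I|)+\log^4A\big).
\]
For $p=2$, the minimality of $A$ yields $A\lesssim\log^4A$. Since $A$ is finite, we conclude that
\begin{equation}\label{eq:window}
A\lesssim1,\qquad v_p(I)\lesssim\sqrt{|I|L(|I|)} .
\end{equation}
The case $I=[0,1]$ is the first bound in \eqref{eq:main}. For this $I$, the same dyadic sum gives
\begin{equation}\label{eq:stable}
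\|F-T_uF\|_p\lesssim u^{1/6}.
\end{equation}
Finally, Lemma \ref{lem:pisier} gives $\|F-F'\|_p\lesssim\|F-T_\delta F\|_p+\sqrt\delta\,N_\delta\lesssim\delta^{1/6}$. \qed

\subsection{Technical challenges and methods}
We give an informal account of Proposition \ref{prop:sep}. The overlap in \eqref{eq:overlap} counts the scales at which two polymers stay together, and it has to be integrable at $\delta=0$. Hypercontractivity separates the polymers after about $1/\delta$ scales, which just fails. We show that the right mechanism separates them at rate $\sqrt\delta$ per step.

Think of $\gamma_s$ as a sequence of digits, and reveal the noise from distant times toward time $s$. Each digit is essentially decided once the noise outside a short window is known. It is still undecided when only the noise outside the previous, longer window is known. So each step makes a sharp random decision. By Gaussian isoperimetry, a $\delta$-perturbation reverses a sharp decision with probability of order $\sqrt\delta$.

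Both facts about digits come from one convexity estimate (Section \ref{sec:stab}): two free energies that are close have polymers that are close. Applied to a resampled window, it shows that a digit is decided. Applied to a small shear, it shows that the law of the next digit is almost translation invariant. Consecutive windows may be very far apart in scale. This absorbs every loss that is polynomial in $A$, and it is why only $\log A$ appears in the final bound.

\section{Shear invariance and the proof of Proposition \ref{prop:path}}\label{sec:shear}

Let $\eta:[0,1]\to\R^d$ be continuous and piecewise linear. The sheared noise $\xi^\eta(t,z)=\xi(t,z+\eta_t)$ is again a white noise. Since $\phi_{x+a}=\phi_x(\cdot-a)+\phi^\lo_a$, we have
\begin{equation}\label{eq:shear}
H(\gamma+\eta)[\xi]=H(\gamma)[\xi^\eta]+G_\eta,\qquad G_\eta=\int_0^1\!\!\int\phi^\lo_{\eta_t}(z)\,\xi(dt,dz).
\end{equation}
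The Gaussian variable $G_\eta$ does not depend on $\gamma$, $\e$ or $\nu$.

Now suppose that $\eta$ vanishes outside the interior of $I$, and put $Y_\eta=\int\dot\eta\cdot d\gamma$. Let $F^\eta$ and $\pi^\eta$ be the free energy and the polymer measure with $H$ replaced by $H+Y_\eta-\frac12\|\dot\eta\|^2$. Set
\[
\Lambda_\eta=\nu\log\langle e^{Y_\eta/\nu}\rangle=F^\eta-F+\tfrac12\|\dot\eta\|^2 .
\]

\begin{lemma}\label{lem:shear}
Given $\G_I$, a sample from $\pi^\eta$ has the same law as $\gamma+\eta$. Moreover, for $|\theta|\leq1$,
\begin{equation}\label{eq:tilt}
\|\Lambda_{\theta\eta}\|_p+\|F^{\theta\eta}-F\|_p\lesssim|\theta|\big(v_p(I)+|I|^2+\|\dot\eta\|^2\big).
\end{equation}
\end{lemma}

\begin{proof}
By the Cameron--Martin formula for the bridge and \eqref{eq:shear}, we have $F^\eta[\xi]=F[\xi^\eta]+G_\eta$, and $\pi^\eta[\xi]$ is the translate of $\pi[\xi^\eta]$ by $\eta$. The noises $\xi^\eta$ and $\xi$ agree outside $I$ and have the same law given $\G_I$. This proves the first claim, and it gives $\|F[\xi^\eta]-F[\xi]\|_p\leq2v_p(I)$. Also,
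\[
\|G_\eta\|_p\lesssim|I|^{1/2}\sup|\eta|\leq|I|\,\|\dot\eta\|\leq|I|^2+\|\dot\eta\|^2 .
\]
So \eqref{eq:tilt} holds for $\theta=\pm1$. The map $\theta\mapsto\Lambda_{\theta\eta}$ is convex and vanishes at $0$. Hence $|\Lambda_{\theta\eta}|\leq|\theta|(|\Lambda_\eta|+|\Lambda_{-\eta}|)$, which gives the general case.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:path}]
Let $I$ be a dyadic interval of length $\tau$. Let $\sigma_I$ be the value of $\gamma$ at the midpoint of $I$, minus the average of its values at the endpoints. Let $\eta$ be the tent on $I$ with height $w=w(\tau)$ in the $i$-th coordinate. Then $Y_\eta=4w\sigma_I^{(i)}/\tau$ and $\|\dot\eta\|^2=4w^2/\tau$.

By \eqref{eq:tilt} and the definition of $A$, we have $\|\Lambda_{\pm\eta}\|_2\lesssim w^2/\tau$. Markov's inequality gives
\[
\pi\big(|Y_\eta|>|\Lambda_\eta|+|\Lambda_{-\eta}|+u\big)\leq2e^{-u/\nu},
\]
and $\nu\leq w^2/\tau$. So $\|Y_\eta\|_2\lesssim w^2/\tau$, and therefore $\|\sigma_I\|_2\lesssim w(\tau)$.

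The $\sigma_I$ are the Schauder coefficients of $\gamma$, so
\[
\|\gamma_s-\gamma_t\|_2\lesssim\sum_{j\geq0}\min\{1,2^j|s-t|\}\,w(2^{-j}).
\]
The function $w(\tau)/\tau^{1/2}$ is nondecreasing and $w(\tau)/\tau^{3/4}$ is nonincreasing. So the sum is $\lesssim w(|s-t|)$.
\end{proof}

\section{Close free energies have close polymers}\label{sec:stab}

Fix $r\in[2\e,1]$ and an interval $J\subset[0,1]$ of length $\tau$. Let $\psi_x$ be the part of $\phi_x$ with $1/r<|k|\leq2/r$. By scaling,
\begin{equation}\label{eq:psi}
\|\psi_x\|\asymp1,\qquad\|\psi_x-\psi_y\|\asymp\min\{1,|x-y|/r\}.
\end{equation}
Define $U(x)=\int_J\int\psi_x(z)\,\xi(dt,dz)$. For a path $\gamma$, let $\bar U(\gamma)$ and $\bar\psi(\gamma)$ be the averages of $U(\gamma_t)$ and $\psi_{\gamma_t}$ over $t\in J$. Project $\xi$ onto the functions that are constant in time on $J$, vanish off $J$, and have frequencies in this band. This shows that $H(\gamma)$ is $\bar U(\gamma)$ plus a term independent of $U$.

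We compare $(F,\pi)$ with a \emph{companion} $(F^\dagger,\pi^\dagger)$ of one of three kinds.
\begin{itemize}
\item[(a)] It is computed after resampling the noise on an interval whose interior is disjoint from $J$. In this case we set $\eta=0$.
\item[(b)] It is $(F^\eta,\pi^\eta)$, with $\sup|\eta|\leq1$.
\item[(c)] It is the polymer from $(0,0)$ to $(1,y)$, with $|y|\leq1$. In this case we set $\eta_t=ty$.
\end{itemize}
In each case the companion's Hamiltonian is $\bar U(\gamma)$ plus a term independent of $U$, and its sample $\gamma^\dagger$ has the law of $\gamma+\eta$. Put $M=\sqrt{\log(A/r)}\geq1$.

\begin{lemma}\label{lem:gap}
Let $\delta\in(0,1]$. Let $\wt F$ and $\wt F^\dagger$ be computed with $U$ replaced by $\wt U=(1-\delta)U+\sqrt{2\delta-\delta^2}\,U^*$, where $U^*$ is an independent copy. Then
\[
(\wt F-\wt F^\dagger)-(F-F^\dagger)=Z+g-g^\dagger ,
\]
where $g,g^\dagger\geq0$ and $\E(g+g^\dagger)\lesssim\delta M\sqrt\tau$. Given the original noises, $Z$ is Gaussian with variance $(2\delta-\delta^2)\,\tau\,\|\langle\bar\psi\rangle-\langle\bar\psi\rangle^\dagger\|^2$. Moreover,
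\begin{equation}\label{eq:thermalvar}
\E\|\bar\psi(\gamma)-\langle\bar\psi\rangle\|^2+\E\|\bar\psi(\gamma^\dagger)-\langle\bar\psi\rangle^\dagger\|^2\lesssim\nu M/\sqrt\tau .
\end{equation}
\end{lemma}

\begin{proof}
The field $\tau^{-1/2}U(r\,\cdot)$ is smooth, stationary and Gaussian, with a law that depends only on $d$. So $\sup_x|U(x)|/\sqrt{\tau\log(2+|x|/r)}$ is bounded in $L^2$. By Cauchy--Schwarz and Proposition \ref{prop:path},
\[
\Psi:=\E\langle\bar U\rangle\lesssim M\sqrt\tau .
\]
Gaussian integration by parts gives $\Psi=(\tau/\nu)\,\E\|\bar\psi(\gamma)-\langle\bar\psi\rangle\|^2$. The same holds for the companion, which proves \eqref{eq:thermalvar}.

Let $V(\gamma)$ be the average of $(\wt U-U)(\gamma_t)$ over $J$, and set $g=\wt F-F-\langle V\rangle$. Jensen's inequality gives $g\geq0$. Since $\E\wt F=\E F$ and $U^*$ is independent of $\pi$, we have $\E g=\delta\Psi$. Define $g^\dagger$ in the same way, and let $Z=\langle V\rangle-\langle V\rangle^\dagger$. Given the original noises, $Z$ is an affine function of $U^*$ with the stated variance.
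\end{proof}

\begin{lemma}\label{lem:stab}
If $J=[s+\tau,s+2\tau]$ with $s\geq0$, then
\[
\E\min\Big\{1,\frac{|\gamma_s-\gamma^\dagger_s|}r\Big\}\lesssim\frac{w(\tau)+\tau\sup|\dot\eta|}r+M\Big(\frac{\nu+\E|F-F^\dagger|}{\sqrt\tau}\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
We may assume that $\E|F-F^\dagger|\leq\sqrt\tau$. A Gaussian variable has absolute mean at least a constant times its standard deviation, and $\wt F-\wt F^\dagger$ has the law of $F-F^\dagger$. So Lemma \ref{lem:gap} gives
\[
\sqrt{\delta\tau}\;\E\|\langle\bar\psi\rangle-\langle\bar\psi\rangle^\dagger\|\lesssim\E|F-F^\dagger|+\delta M\sqrt\tau .
\]
Take $\delta=(\nu+\E|F-F^\dagger|)/\sqrt\tau$, which we may also assume is at most $1$. Together with \eqref{eq:thermalvar}, this bounds $\E\|\bar\psi(\gamma)-\bar\psi(\gamma^\dagger)\|$ by a constant times the last term in the statement. By \eqref{eq:psi} and Proposition \ref{prop:path}, replacing $\bar\psi(\gamma)$ and $\bar\psi(\gamma^\dagger)$ by $\psi_{\gamma_s}$ and $\psi_{\gamma^\dagger_s}$ costs at most a constant times the first term. The lower bound in \eqref{eq:psi} finishes the proof.
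\end{proof}

\section{Proof of Proposition \ref{prop:sep}}\label{sec:sep}

We keep the notation of Proposition \ref{prop:sep}, and we write $\xi'$ for the perturbed noise. The viscosity matters below the length $\nu^{3/2}$, so we treat the two ranges of scales separately.

\subsection{Above the viscous scale}

\begin{lemma}\label{lem:chain}
Let $\e\vee\nu^{3/2}\leq\ell\leq1$ and $0<\kappa\leq1/(AL(\ell))$. If the integer $N\geq1$ satisfies $\kappa^{34N}t_0^{3/4}\geq\ell$, then
\[
\P(|\gamma_s-\gamma'_s|\leq\ell)\lesssim N\kappa^2+e^{-c\sqrt\delta N}.
\]
\end{lemma}

\begin{proof}
\emph{Scales and digits.} For $1\leq j\leq N$, define
\[
t_j=\kappa^{45j}t_0,\qquad r_j^{4/3}=\kappa^{30}t_{j-1}=\kappa^{-15}t_j,\qquad\tau_j=\kappa^4r_j^{4/3}.
\]
For $0\leq j\leq N$, let $I_j=[s-t_j,s+t_j]\subset I$. The interval $[s+\tau_j,s+2\tau_j]$ lies in $I_{j-1}$ and is disjoint from $I_j$.

The hypothesis on $N$ gives $r_j\geq\kappa^{-11}\ell$. Hence $r_j\geq2\e$, $\nu\leq\kappa^7r_j^{2/3}$ and $t_j\geq\ell^2$. In particular, $AL(t)\lesssim1/\kappa$ for all $t\in[t_N,1]$. Therefore
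\[
v_2(I_j)\lesssim\sqrt{t_j/\kappa},\qquad w(\tau_j)\lesssim\kappa^{-1/4}\tau_j^{3/4},\qquad\log(A/r_j)\lesssim1/\kappa .
\]

Let $\omega_1,\dots,\omega_N$ be uniform on $[0,1)^d$ and independent of everything else. Define $Q_j(x)=\lfloor x/r_j+\omega_j\rfloor\in\mathbb Z^d$, so that
\begin{equation}\label{eq:grid}
\P(Q_j(x)\neq Q_j(y))\lesssim\min\{1,|x-y|/r_j\}.
\end{equation}
Let $\G_j$ be generated by $\G_{I_j}$ and the $\omega$'s.

Apply Lemma \ref{lem:stab} with $r=r_j$ and $\tau=\tau_j$. Since $\sqrt{\tau_j}=\kappa^2r_j^{2/3}$, it gives the implication
\begin{equation}\label{eq:digit}
\E|F-F^\dagger|\lesssim\kappa^7r_j^{2/3},\quad\sup|\dot\eta|\leq\frac{r_j}{t_{j-1}}\qquad\Longrightarrow\qquad\P\big(Q_j(\gamma_s)\neq Q_j(\gamma^\dagger_s)\big)\lesssim\kappa^2 .
\end{equation}

\emph{The $j$-th digit is decided by $\G_j$.} Take the companion obtained by resampling the noise on $I_j$. Then $\E|F-F^\dagger|\leq2v_2(I_j)\lesssim\kappa^7r_j^{2/3}$, so \eqref{eq:digit} applies. Given $\G_j$, the two digits are independent with a common law $p_j$. Thus $\E\sum_zp_j(z)^2\geq1-C\kappa^2$. Let $\widehat Q_j$ be a $\G_j$-measurable mode of $p_j$. Since $\max_zp_j(z)\geq\sum_zp_j(z)^2$, we get
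\begin{equation}\label{eq:decided}
\P(Q_j(\gamma_s)\neq\widehat Q_j)\lesssim\kappa^2 .
\end{equation}

\emph{The $j$-th digit is not decided by $\G_{j-1}$.} Let $\eta$ be the tent on $I_{j-1}$ with $\eta_s=r_je_1$, and take the companion $(F^\eta,\pi^\eta)$. This tent is $\theta=r_jt_{j-1}^{-3/4}\leq1$ times the tent of height $t_{j-1}^{3/4}$. So \eqref{eq:tilt} gives
\[
\E|F-F^\eta|\lesssim\theta\sqrt{t_{j-1}/\kappa}=\kappa^7r_j^{2/3},
\]
and \eqref{eq:digit} applies again.

Let $q_j$ be the law of $Q_j(\gamma_s)$ given $\G_{j-1}$. By Lemma \ref{lem:shear}, the conditional law of $Q_j(\gamma_s^\dagger)$ is the translate of $q_j$ by $e_1$. So the total variation distance between $q_j$ and this translate has mean $\lesssim\kappa^2$. Testing on the set $\{z-ne_1:n\geq0\}$ shows that this distance is at least $q_j(z)$, for every $z$. Hence $\E\max_zq_j(z)\lesssim\kappa^2$. Define
\[
B_j=\Big\{\max_z\P(\widehat Q_j=z\mid\G_{j-1})\leq\tfrac12\Big\}\in\G_{j-1}.
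\]
By \eqref{eq:decided} and Markov's inequality, $\P(B_j^c)\lesssim\kappa^2$.

\emph{Comparing the two noises.} Define $\widehat Q'_j$ and $B'_j$ from $\xi'$, using the same $\omega$'s. Let $\mathscr K_j$ be generated by the $\omega$'s and by both noises outside $I_j$. The event
\[
E_j=B_j\cap B'_j\cap\{\widehat Q_j=\widehat Q'_j\}
\]
belongs to $\mathscr K_j$. Given $\mathscr K_{j-1}$, the two noises on $I_{j-1}$ are $\delta$-perturbations of each other, and $\widehat Q_j,\widehat Q_j'$ are functions of them. On $B_j\cap B'_j$, neither function takes any value with probability above $1/2$. Lemma \ref{lem:iso} therefore gives $\P(E_j\mid\mathscr K_{j-1})\leq1-c\sqrt\delta$. It follows that
\[
\P(E_1\cap\dots\cap E_N)\leq e^{-c\sqrt\delta N}.
\]

Suppose that $|\gamma_s-\gamma'_s|\leq\ell$ and that $E_j$ fails. Then either $B_j\cap B_j'$ fails, or one of the two digits differs from its predictor, or $Q_j(\gamma_s)\neq Q_j(\gamma'_s)$. By \eqref{eq:grid}, \eqref{eq:decided} and $\ell/r_j\leq\kappa^{11}$, the total probability of this is $\lesssim\kappa^2$. Summing over $j$ proves the lemma.
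\end{proof}

\subsection{Below the viscous scale}

\begin{lemma}\label{lem:thermal}
If $J=[s-\tau,s+\tau]\subset[0,1]$, then for every $\ell>0$,
\[
\E\sup_x\pi(|\gamma_s-x|\leq\ell)\lesssim\frac\ell{\sqrt{\nu\tau}}+\frac{\sqrt{\tau L(\nu\tau)\log A}}\nu .
\]
\end{lemma}

\begin{proof}
We may assume that the right side is small. Write the contribution of $J$ to $H$ as $H^\lo+H^{\mathrm{hi}}$, according to whether $|k|\leq1$ or $|k|>1$. Let $\pi_1$ be the polymer measure without $H^\lo$, and let $\pi_0$ be the one without both terms. Under $\pi_0$, the law $\mu$ of $\gamma_s$ is a mixture of Gaussians with variance $\nu\tau/2$. So every ball of radius $\ell$ has $\mu$-measure $\lesssim\ell/\sqrt{\nu\tau}$. It remains to compare the marginals in total variation.

The symmetrized relative entropy of $\pi$ and $\pi_1$ equals $\nu^{-1}(\langle H^\lo\rangle-\langle H^\lo\rangle_{\pi_1})$. The second term has mean zero. By Gaussian integration by parts and Proposition \ref{prop:path}, the mean of the entropy is at most
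\[
\nu^{-2}\int_J\E\|\phi^\lo_{\gamma_t}\|^2dt\lesssim\nu^{-2}\tau\log A .
\]
Pinsker's inequality now handles $\pi$ and $\pi_1$.

Next let $Z(x)$ be the $\pi_0$-expectation, given $\gamma_s=x$, of $e^{H^{\mathrm{hi}}/\nu}$ normalized to have mean one. The marginal of $\pi_1$ is proportional to $Z(x)\mu(dx)$. So its total variation distance from $\mu$ is at most $\int|Z-1|\,d\mu$. Let $\E_J$ average over $H^{\mathrm{hi}}$, which is independent of $\pi_0$, and let $\Gamma$ be the difference of two independent $\pi_0$-paths conditioned to pass through $x$ at time $s$. By Lemma \ref{lem:kernel}, there is $\beta\asymp\tau/\nu^2$ such that
\[
\E_JZ(x)^2\leq\mathrm E_\Gamma\exp\Big(\frac\beta{2\tau}\int_J\log(1+|\Gamma_t|^{-1})\,dt\Big)\leq\Big(\frac1{2\tau}\int_J\mathrm E_\Gamma(1+|\Gamma_t|^{-1})^{1/2}dt\Big)^{2\beta}.
\]
The last step is Jensen's inequality, used twice, with $\beta\leq1/2$. Given its endpoints, $\Gamma$ is a Brownian bridge on each half of $J$. So the last average is $\lesssim(\nu\tau)^{-1/4}$. Since $\E_JZ(x)=1$, we get $\E_J(Z(x)-1)^2\lesssim\tau L(\nu\tau)/\nu^2$, which completes the proof.
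\end{proof}

\subsection{Conclusion}
Let $\ell=t_0^{3/4}e^{-m}\geq\e$, and let $\kappa=\exp(-m^{1/4})$. We have $L(\ell)\leq(1+m)L(t_0)$. So $\kappa\leq1/(AL(\ell))$ if the constant $C$ in Proposition \ref{prop:sep} is large enough.

If $\ell e^{m/2}\geq\nu^{3/2}$, apply Lemma \ref{lem:chain} with $\ell e^{m/2}$ in place of $\ell$ and $N=\lfloor m^{3/4}/68\rfloor$. This gives the claimed bound.

Otherwise $\nu\geq\ell^{2/3}e^{m/3}$. Take $\tau=\ell^{4/3}e^{m/6}\leq t_0$ in Lemma \ref{lem:thermal}. Both $\ell/\sqrt{\nu\tau}$ and $\sqrt\tau/\nu$ are at most $e^{-m/4}$, and $\nu\tau\geq\ell^2$. Since $\gamma$ and $\gamma'$ are conditionally independent, we get
\[
\P(|\gamma_s-\gamma'_s|\leq\ell)\lesssim e^{-m/4}\kappa^{-1/2}\lesssim\exp(-m^{1/4}).
\]
This proves Proposition \ref{prop:sep}. \qed

\section{Proofs of \eqref{eq:incr} and Theorem \ref{thm:limit}}\label{sec:limit}

From now on we use \eqref{eq:window}. In particular, $\|\gamma_s-\gamma_t\|_2\lesssim|s-t|^{1/2}$.

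\subsection{Spatial increments}\label{sec:space}
Let $\widehat F(x,y)=F_{\e,\nu}(0,x;1,y)+\frac12|x-y|^2$ and $X(y)=\widehat F(0,y)-F$. Apply \eqref{eq:shear} with affine $\eta$. It shows that $\widehat F$ has stationary increments, that $\E\widehat F(x,y)=\E F$, and that
\begin{equation}\label{eq:growth}
\|\widehat F(x,y)-\E F\|_p\lesssim\sqrt{\log(2+|x|+|y|)} .
\end{equation}
This gives the upper bound in \eqref{eq:incr}.

The variance of $X(y)$ is at least that of its first chaos, which is $\|\E DX(y)\|^2$. The polymer ending at $y$ has the law of $t\mapsto\gamma_t+ty$. So
\[
\Var X(y)\geq(2\pi)^{-d}\int_0^1\int_{|k|\leq1}|e^{-itk\cdot y}-1|^2\,|\E e^{-ik\cdot\gamma_t}|^2\,\frac{dk}{|k|^d}\,dt .
\]
Since $\|\gamma_t\|_2\lesssim1$, we have $|\E e^{-ik\cdot\gamma_t}|\geq1/2$ for $|k|\leq c$. The integral over these $k$ is of order $\log(1+|y|^2)$. This proves \eqref{eq:incr}, and with it Theorem \ref{thm:bounds}.

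Now let $\tau=|y|\leq1/2$. Write $ty=\zeta_t+\eta_t$, where $\eta$ is zero until time $1-\tau$ and then increases linearly to $y$. Then $\zeta$ is a tent on $[0,1]$ with $\|\dot\zeta\|^2\leq2\tau$. By \eqref{eq:shear},
\[
\widehat F(0,y)=F^\zeta[\xi^\eta]+G_\eta .
\]
Applying \eqref{eq:tilt} to $\zeta/\sqrt\tau$ with $\theta=\sqrt\tau$ gives $\|F^\zeta-F\|_p\lesssim\sqrt\tau$. The noises $\xi^\eta$ and $\xi$ differ only on $[1-\tau,1]$, so \eqref{eq:window} gives $\|F[\xi^\eta]-F[\xi]\|_p\lesssim\sqrt{\tau L(\tau)}$. Therefore
\begin{equation}\label{eq:holder}
\|X(y)\|_p\lesssim|y|^{1/3},\qquad|y|\leq1/2 .
\end{equation}
By time reversal, the same bound holds in the first variable.

We now apply Kolmogorov's criterion on unit cubes, with $p$ large, together with \eqref{eq:growth}. It shows that the local H\"older norms of $\widehat F-\E F$, with exponent $1/4$, are bounded in every $L^p$. So is
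\begin{equation}\label{eq:sup}
\sup_{x,y}\frac{|\widehat F(x,y)-\E F|}{1+|x|+|y|}.
\end{equation}
By \eqref{eq:scaling}, these bounds hold on any fixed time interval once $\e$ and $\nu$ are small. They also show that the limit defining $F_{0,\nu}$ is locally uniform in $L^p$. So in Theorem \ref{thm:limit} we may replace each $\e_n=0$ by a sufficiently small positive number.

\subsection{Compactness in $L^2$}

\begin{lemma}\label{lem:compact}
If $\e_n\to0$ and $\nu_n\leq1$, then the variables $F-\E F$ with parameters $(\e_n,\nu_n)$ form a relatively compact subset of $L^2$.
\end{lemma}

\begin{proof}
By \eqref{eq:stable}, it suffices to treat $G=T_uF-\E F$ for fixed $u\in(0,1]$, with $I=[0,1]$. Fix a small $r$ and take $\e<r$. Split $DG$ into the frequencies $|k|>1/r$ and $|k|\leq1/r$.

As in \eqref{eq:overlap}, Lemma \ref{lem:kernel} bounds the mean square of the high part by a constant times
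\[
\int_0^1\E\log\Big(1+\frac r{\e\vee|\gamma_s-\gamma'_s|}\Big)ds .
\]
The event $|\gamma_s-\gamma'_s|\geq\sqrt r$ contributes at most $\sqrt r$. On its complement, use Cauchy--Schwarz, \eqref{eq:K}, and Proposition \ref{prop:sep} with $\ell=\sqrt r$. By dominated convergence in $s$, the integral tends to zero as $r\to0$, uniformly in $\e<r$ and $\nu$.

Let $\Phi^r_\gamma$ be the low part of $\Phi_\gamma$. The map $\gamma\mapsto\Phi^r_\gamma$ does not depend on $\e$. It is Lipschitz on $L^2([0,1])$, and its norm grows at most logarithmically. The laws of $\gamma$ are tight in $L^2([0,1])$, by Proposition \ref{prop:path}. So there are finite-rank orthogonal projections $\Pi$, not depending on $n$, that make $\E\|(1-\Pi)\Phi_\gamma^r\|^2$ uniformly as small as we like. By Jensen's inequality, the same holds for the low part of $DG$.

Thus $\E\|(1-\Pi)DG\|^2$ can be made arbitrarily small for all large $n$. By the Poincar\'e inequality, $G$ is then close in $L^2$ to its conditional expectation given $\Pi\xi$. By \eqref{eq:N}, these conditional expectations are bounded in the Gaussian Sobolev space of a fixed finite-dimensional space. That space embeds compactly in $L^2$, so the family is totally bounded.
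\end{proof}

\subsection{Proof of Theorem \ref{thm:limit}}
Write $F_n=F_{\e_n,\nu_n}$ and $a_n(t)=\E F_n(0,0;t,0)$. By \eqref{eq:scaling} and \eqref{eq:shear}, the conclusion of Lemma \ref{lem:compact} holds for $F_n(s,x;t,y)-a_n(t-s)$ at every fixed $(s,x;t,y)$. Indeed, this variable comes from the one in the lemma by three operations that do not depend on $n$: a multiplication, a measure-preserving change of the noise, and the addition of a fixed variable.

Choose a subsequence along which it converges in $L^2$ at all rational points. By Section \ref{sec:space}, the convergence is locally uniform in $(x,y)$ and holds in every $L^p$. Call the limit $\LL_0$.

For $s<t<u$, put $\sigma=(t-s)(u-t)/(u-s)$. The Chapman--Kolmogorov equation reads
\[
F_n(s,x;u,z)=\nu_n\log\int(2\pi\nu_n\sigma)^{-d/2}\exp\big\{\nu_n^{-1}[F_n(s,x;t,y)+F_n(t,y;u,z)]\big\}\,dy .
\]
Subtract $a_n(t-s)+a_n(u-t)$ from both sides. The sum in square brackets then converges locally uniformly. By \eqref{eq:sup}, it is at most $C-c|y|^2$, with tight random $C$. By Laplace's method, the right side converges in probability to $\max_y[\LL_0(s,x;t,y)+\LL_0(t,y;u,z)]$.

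It follows that the numbers $a_n(u-s)-a_n(t-s)-a_n(u-t)$ converge. Hence $a_n(t)-ta_n(1)$ converges for every rational $t>0$. With $c_n=a_n(1)$, we obtain the stated convergence and properties (1) and (2). Property (4) follows from \eqref{eq:ch} by the same use of Laplace's method. The bounds \eqref{eq:main} and \eqref{eq:incr} pass to the limit.

Suppose finally that $\LL$ is Gaussian. For each $y$, the variable $\LL(0,0;2,0)-\LL(0,0;1,y)-\LL(1,y;2,0)$ is then Gaussian and nonnegative, so it is constant. Subtracting the case $y=0$ shows that
\[
[\LL(0,0;1,y)-\LL(0,0;1,0)]+[\LL(1,y;2,0)-\LL(1,0;2,0)]
\]
is constant. The two brackets are independent, so each is constant. This contradicts \eqref{eq:incr}. \qed

\section{Proof of Theorem \ref{thm:nokpz}}\label{sec:nokpz}

Suppose that such sequences exist. Set $\nu_n=T_n^{-1/2}$, $a_n=\alpha_nT_n^{-1/2}$ and $b_n=\beta_nT_n^{-3/4}$. Let $X_n$ be the process $X$ of Section \ref{sec:space}, with $\e=0$ and $\nu=\nu_n$. By \eqref{eq:scaling},
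\[
a_n^{-1}\big[X_n(b_nx)-\tfrac12b_n^2x^2\big]\Longrightarrow\mathcal A(x)-\mathcal A(0)-x^2 .
\]
The law of $X_n(y)$ is symmetric, by reflection invariance and stationarity of increments. So the centers of symmetry $-b_n^2/(2a_n)$ converge to the mean of the limit at $x=1$, which is $-1$. Therefore
\begin{equation}\label{eq:airy}
2X_n(b_nx)/b_n^2\Longrightarrow\mathcal A(x)-\mathcal A(0).
\end{equation}
After passing to a subsequence, there are three cases.

\emph{Case $b_n\to\infty$.} The upper bound in \eqref{eq:incr} forces the left side of \eqref{eq:airy} to tend to zero. This is impossible, since $\mathcal A(1)-\mathcal A(0)$ is not zero.

\emph{Case $b_n\to b\in(0,\infty)$.} By \eqref{eq:growth}, second moments converge in \eqref{eq:airy}. The lower bound in \eqref{eq:incr} then shows that $\Var(\mathcal A(x)-\mathcal A(0))\to\infty$ as $x\to\infty$. This is impossible for a stationary process with finite variance.

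\emph{Case $b_n\to0$.} We drop the index $n$, and we first take $0<\e\leq b/2$. Use Lemma \ref{lem:gap} with companion (c) and
\[
y=r=b,\qquad J=[1-b^2,1],\qquad\delta=\sqrt b .
\]
Since $b,\nu\to0$, we have $w(b^2)=o(b)$. So during $J$ the two polymers are within $o(b)$ of $0$ and of $b$, respectively, in mean square. By \eqref{eq:psi}, $\|\langle\bar\psi\rangle-\langle\bar\psi\rangle^\dagger\|$ is bounded below with probability tending to one.

On that event, $Z$ has conditional standard deviation at least $cb^{5/4}$. On the other hand, $\E(g+g^\dagger)\lesssim b^{3/2}\sqrt{L(b)}=o(b^{4/3})$. Hence $\P(|\wt X(b)-X(b)|\leq2b^{4/3})\to0$, where $\wt X$ is computed from $\wt U$. The variables $\wt X(b)$ and $X(b)$ have the same law, so
\[
\liminf\P(|X(b)|\geq b^{4/3})\geq\tfrac12 .
\]
The estimate is uniform in $\e\leq b/2$, so it holds for $\e=0$. Thus $X_n(b_n)/b_n^2$ is not tight, which contradicts \eqref{eq:airy}. \qed

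\appendix
\section{Auxiliary estimates}

\begin{lemma}\label{lem:kernel}
For $\e<r\leq1$ and $x\in\R^d$,
\[
\Big|\int_{1/r<|k|\leq1/\e}\cos(k\cdot x)\,\frac{dk}{|k|^d}\Big|\lesssim\log\Big(1+\frac r{\e\vee|x|}\Big).
\]
\end{lemma}

\begin{proof}
Let $j(z)$ be the average of $\cos(z\omega_1)$ over the unit sphere. For $x\neq0$, the integral is a constant times $\int_{|x|/r}^{|x|/\e}j(z)\,dz/z$. The function $j$ is bounded and has a bounded primitive. So integration by parts gives $|\int_a^bj(z)\,dz/z|\lesssim1/a$ for $b\geq a\geq1$. If $|x|\geq r$, this gives the bound $Cr/|x|$. If $|x|<r$, the range $z\leq1$ contributes at most $\log(r/(\e\vee|x|))$, and the rest is bounded. The case $x=0$ is immediate.
\end{proof}

For the next two lemmas, put $\xi_\theta=\xi\cos\theta+\xi^*\sin\theta$ on $I$, and $\xi_\theta=\xi$ elsewhere. The first lemma is the rotation argument of Maurey and Pisier \cite{Pis}.

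\begin{lemma}\label{lem:pisier}
If $\xi'$ is a $\delta$-perturbation of $\xi$ on $I$ and $G$ is Malliavin differentiable in $L^p$, then
\[
\|G[\xi]-G[\xi']\|_p\lesssim\sqrt\delta\,\big\|\,\|\mathbf 1_IDG\|\,\big\|_p .
\]
\end{lemma}

\begin{proof}
The derivative $\partial_\theta\xi_\theta$ is a white noise on $I$, independent of $\xi_\theta$. So given $\xi_\theta$, the variable $\partial_\theta G[\xi_\theta]$ is centered Gaussian with standard deviation $\|\mathbf 1_IDG[\xi_\theta]\|$. Integrate over $0\leq\theta\leq\arccos(1-\delta)\lesssim\sqrt\delta$.
\end{proof}

The second lemma uses the subadditivity argument of \cite{KO}.

\begin{lemma}\label{lem:iso}
Let $f$ and $f'$ be functions of the noise on $I$, with values in a countable set. Suppose that neither takes any value with probability above $1/2$. If $\xi'$ is a $\delta$-perturbation of $\xi$ on $I$, then $\P(f[\xi]=f'[\xi'])\leq1-c\sqrt\delta$.
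\end{lemma}

\begin{proof}
Let $S_\theta(f,f')=\P(f[\xi_0]=f'[\xi_\theta])$ for $\theta\in[0,\pi/2]$. By the chaos expansion, this is a positive semidefinite form in the indicators of the level sets, and $S_\theta(f,f)$ is nonincreasing in $\theta$. By Cauchy--Schwarz, it suffices to treat $f'=f$.

Let $\theta=\arccos(1-\delta)$ and $n=\lceil\pi/(2\theta)\rceil\lesssim\delta^{-1/2}$. The noises $\xi_0$ and $\xi_{\pi/2}$ are independent on $I$. Splitting the quarter turn into $n$ equal steps gives
\[
\tfrac12\leq\P(f[\xi_0]\neq f[\xi_{\pi/2}])\leq n\big(1-S_{\pi/(2n)}(f,f)\big)\leq n\big(1-S_\theta(f,f)\big).\qedhere
\]
\end{proof}

\end{document}
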